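\documentclass{amsart}

\usepackage{amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\ZG}{{\mathbb Z}G}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\til}{\widetilde}
\newcommand{\ddb}{i\partial\overline{\partial}}

\begin{document}

\title{Semistability at infinity for K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the fundamental group of every compact K\"ahler manifold is semistable at
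infinity. In particular, Geoghegan's $H_1$--semistability conjecture holds for all
projective groups, and the second homotopy group of every compact K\"ahler surface is free
abelian. Biswas and Mj obtained the homological statement for torsion-free fundamental
groups of projective manifolds with holomorphically convex universal cover. One part of
our proof is purely group theoretic: it shows that every finitely presented group with
Kazhdan's property (T) is semistable at infinity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

The semistability conjecture predicts that every finitely presented group $G$ is
semistable at infinity. For one-ended $G$, this means that any two proper rays in a
Cayley complex of $G$ are properly homotopic. A weaker conjecture of Geoghegan, the
$H_1$--semistability conjecture, predicts that $H^2(G,\,\ZG)$ is free abelian
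\cite{GM, geogh}. Both are known for hyperbolic, one-relator, Coxeter and Artin groups,
among others; Mihalik's survey \cite{manual} records the known cases.

Biswas and Mj \cite{BM} brought the question into complex geometry. They showed that
$H^2(G,\,\ZG)$ is free abelian if $G$ is torsion-free and is the fundamental group of a
smooth projective variety with holomorphically convex universal cover. By \cite{ekpr},
this includes the torsion-free linear projective groups. The convexity hypothesis would be
automatic under the Shafarevich conjecture, but a counterexample to that conjecture has
recently been announced \cite{oai}. We remove both hypotheses, allow K\"ahler manifolds,
and obtain the homotopical conclusion.

\begin{theorem}[{See Theorem \ref{main}}]\label{intro-main}
The fundamental group of any compact connected K\"ahler manifold is semistable at infinity.
\end{theorem}

\begin{cor}[{See Corollary \ref{h2}}]
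For every K\"ahler group $G$, and in particular for every projective group, the abelian
group $H^2(G,\,\ZG)$ is free.
\end{cor}

The proof divides according to whether $G$ has Kazhdan's property (T). If it does not,
then harmonic maps provide plurisubharmonic functions on the universal cover. If it does,
then no complex geometry is needed.

\begin{theorem}[{See Theorem \ref{kazhdan}}]\label{intro-T}
Every finitely presented group with property {\rm (T)} is semistable at infinity.
\end{theorem}

The second homotopy group of a smooth projective surface is known to be free abelian when
the universal cover is holomorphically convex. This is proved in \cite[Section 3]{BM},
following Gurjar and Deligne; see \cite{GK, GP} for particular classes of surfaces. It
holds in general.

\begin{cor}[{See Corollary \ref{pi2}}]
If $X$ is a compact K\"ahler surface, then $\pi_2(X)$ is free abelian.
\end{cor}

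The application to duality groups in \cite{BM} extends as well.

\begin{prop}[{See Proposition \ref{dual}}]
A K\"ahler group of cohomological dimension two is a duality group whose dualizing module
is free abelian.
\end{prop}

We do not settle either conjecture for arbitrary finitely presented groups.
Theorems \ref{intro-main} and \ref{intro-T} rest on the following ingredients.
\begin{enumerate}
\item An energy estimate on coverings of the complement of a finite set in a Cayley
complex (Section \ref{secT}). It comes from Ozawa's sum of squares characterization of
property (T) \cite{ozawa}. Related uses of property (T) are Kun's work on approximate
actions \cite{kun} and the codimension two inequalities of Bader and Sauer \cite{BS}.

\item Morse theory in the manner of Andreotti and Frankel \cite{AF}, applied to a
plurisubharmonic function that need be neither proper nor strictly plurisubharmonic
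(Section \ref{secM}). Simpson's Lefschetz theorem for holomorphic one-forms
\cite{simpson} is a precedent for this kind of argument.

\item The equivariant holomorphic maps to Hilbert space given by Mok \cite{mok1} and
Korevaar--Schoen \cite{KS}, whose geometry was studied in \cite{mok2}.

\item For such maps of rank one, the theorem of Gromov and Schoen \cite{GS}, combined
with Galois conjugation as in the work of Corlette and Simpson \cite{CS}
(Section \ref{secK}).
\end{enumerate}
A recent preprint of Jiang and Li \cite{JL} states that every K\"ahler group is
projective. We do not use this.

\section{Preliminaries}

\subsection{Semistability}

Let $Y$ be the universal cover of a finite connected CW complex with fundamental group
$G$. Let $K_1\subset K_2\subset\cdots$ be an exhaustion of $Y$ by compact sets, and let
$r$ be a proper ray with $r([i,\infty))\cap K_i=\emptyset$. Change of base point along $r$
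makes the groups $\pi_1(Y\setminus K_i,\,r(i))$ into an inverse sequence. The group $G$ is
\textbf{semistable at infinity} if, for every $r$, this sequence satisfies the
Mittag-Leffler condition: for each $i$, the images of the later terms in the $i$-th term
are eventually constant. This depends only on $G$ \cite[Chapter 16]{geogh}. For finite
groups the condition is vacuous.

\begin{lemma}\label{crit}
Suppose that every compact $K\subset Y$ lies in a compact set $K'$ with the following
property. For every compact $K''$ and all but finitely many vertices $x$, every edge loop
in $Y\setminus K'$ based at $x$ is homotopic in $Y\setminus K$, relative to $x$, to a loop
in $Y\setminus K''$. Then $G$ is semistable at infinity.
\end{lemma}

\begin{proof}
We may assume that $r$ is an edge path. Take $K=K_i$. By cellular approximation, there is
$j$ such that $K'\subset K_j$ and every loop in $Y\setminus K_j$ based at a vertex is
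homotopic in $Y\setminus K'$ to an edge loop. Let $k\geq j$ and $K''=K_k$. Given a class
in $\pi_1(Y\setminus K_j)$, move its base point to a vertex far out on $r$. The hypothesis
shows that its image in $\pi_1(Y\setminus K_i)$ comes from $\pi_1(Y\setminus K_k)$. So the
images are constant from the index $j$ on.
\end{proof}

\begin{theorem}\label{known}
Let $G$ be a finitely presented group.
\begin{enumerate}
\item {\rm (Brick \cite{brick})} If $G$ is quasi-isometric to a finitely presented group
that is semistable at infinity, then $G$ is semistable at infinity.
\item {\rm (Mihalik \cite{mih})} If $G$ has an infinite, finitely generated normal subgroup
of infinite index, then $G$ is semistable at infinity.
\item {\rm (Geoghegan--Mihalik \cite{GM})} If $G$ is semistable at infinity, then
$H^2(G,\,\ZG)$ is free abelian.
\end{enumerate}
\end{theorem}

\subsection{K\"ahler groups}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n$,
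with universal cover $\til X$. Its fundamental group $G$ is called a \textbf{K\"ahler
group}. Functions, forms and metrics on $X$ keep their names when pulled back to $\til X$.
We need three results from the theory of harmonic maps.

\begin{theorem}[\cite{mok1, KS}; see also \cite{mok2}]\label{mok}
If $G$ does not have property {\rm (T)}, then there are an action of $G$ by complex affine
isometries on a Hilbert space $\cH$ and a nonconstant equivariant holomorphic map
$F:\til X\longrightarrow\cH$.
\end{theorem}

Equivalently, $X$ carries a nonzero closed holomorphic one-form with values in a flat
unitary Hilbert bundle; the map $F$ is a primitive of this form.

\begin{theorem}[{\cite[Section 9]{GS}; see also \cite[Chapter 6]{abckt}}]\label{gs}
If $G=A*_CB$ with $[A:C]\geq3$ and $[B:C]\geq2$, then a finite cover of $X$ maps
holomorphically onto a compact Riemann surface of genus at least two.
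\end{theorem}

\begin{theorem}[\cite{don, corl, sampson}; see also {\cite[Chapter 6]{abckt}}]\label{harm}
Let $\rho:G\longrightarrow{\rm PSL}_2(\C)$ have Zariski dense image. Then there is a
$\rho$--equivariant pluriharmonic map $f$ from $\til X$ to the hyperbolic space $\Hy^3$.
The Levi-Civita connection makes $f^*T\Hy^3\otimes\C$ a holomorphic vector bundle, and
$\partial f$ is a holomorphic one-form with values in it.
\end{theorem}

\section{Kazhdan groups}\label{secT}

In this section $G$ is any infinite finitely presented group with property (T). Such a
group is non-amenable and has a fixed point whenever it acts on a tree \cite{bhv}. By
Stallings' theorem it is therefore one-ended.

\subsection{Sections of coverings}

Fix a finite presentation with generating set $S$. Let $Y$ be the Cayley complex; its
vertex set is $G$, and its edges are $(x,xs)$ with $s\in S$. Let $B(r)\subset G$ be the
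ball of radius $r$ about $1$. For a finite set $A\subset G$, let $Y_A$ be the largest
subcomplex of $Y$ having no vertex in $A$. We call $A$ \textbf{filled} if $Y_A$ is
connected. Since $G$ is one-ended, any finite set becomes filled when we add the vertices
of the finite components of its complement.

Fix a nonempty filled set $A$. Let $Z\longrightarrow Y_A$ be a covering, of any degree,
with fibers $Z_x$. For a finite set $D\supset A$, a \textbf{section off} $D$ is a choice of
points $\sigma(x)\in Z_x$, $x\in G\setminus D$, such that every edge $(x,xs)$ of $Y_D$
lifts to an edge from $\sigma(x)$ to $\sigma(xs)$. We shall deduce semistability from the
following extension property.

\begin{prop}\label{extend}
There is $R$, depending only on $A$, such that $A\subset B(R)$ and the following holds. If
a covering $Z\longrightarrow Y_A$ has a section $\sigma_0$ off some finite set, then it has
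a section off $B(R)$ that agrees with $\sigma_0$ at all but finitely many vertices.
\end{prop}

\subsection{An energy estimate}

We first bound the cardinality of the exceptional set.

\begin{lemma}\label{count}
There is $N$, depending only on $A$, with the following property. For $Z$ and $\sigma_0$
as above, there are a set $D\supset A$ with $|D|\leq N$ and a section off $D$ that agrees
with $\sigma_0$ at all but finitely many vertices.
\end{lemma}

\begin{proof}
\emph{Step 1: an action of the free group.} As $Y_A$ is connected, all fibers of $Z$ have
the same cardinality. Choose a set $Z_x$ of this cardinality for each $x\in A$. Each edge
$(x,xs)$ of $Y_A$ determines a bijection $Z_x\longrightarrow Z_{xs}$; for the remaining
edges choose such a bijection arbitrarily. This defines a right action of the free group
$\F$ on $S$ on the set $V=\bigsqcup_{x\in G}Z_x$, with $Z_x\cdot w=Z_{xw}$.

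Suppose that $w\in\F$ is trivial in $G$. The corresponding loop at $1$ is null-homotopic in
a finite subcomplex of $Y$, and all but finitely many translates of this subcomplex lie in
$Y_A$. Hence
\begin{equation}\label{fix}
\text{$w$ fixes $Z_x$ pointwise for all $x$ outside a finite set depending only on $w$ and $A$.}
\end{equation}

The algebra $\R\F$ acts on real functions on $V$ by $(wu)(z)=u(zw)$. Write
$\langle a,b\rangle=\sum_{z\in V}a(z)b(z)$ and $\|a\|^2=\langle a,a\rangle$ when $a$ has
finite support. For such $a$ we have $\langle\xi a,b\rangle=\langle a,\xi^*b\rangle$,
where $*$ is the linear extension of $w\longmapsto w^{-1}$.

Put $\Delta=\sum_{s\in S}(1-s)^*(1-s)$. By Ozawa's theorem \cite{ozawa}, property (T)
gives $\kappa>0$ and finitely many $\xi_i\in\R G$ such that
$\Delta^2-\kappa\Delta=\sum_i\xi_i^*\xi_i$ in $\R G$. Applying the augmentation, we see
that each $\xi_i$ has augmentation zero. Lift the $\xi_i$ to $\R\F$. Then
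\begin{equation}\label{sos}
\Delta^2-\kappa\Delta\,=\,\sum_i\xi_i^*\xi_i+\eta\qquad\text{in }\R\F,
\end{equation}
where $\eta$ is a linear combination of differences $w-w'$ with $w=w'$ in $G$. By
\eqref{fix} there is a finite set $A_1\subset G$, depending only on $A$, such that $\eta u$
vanishes on $Z_x$ for every function $u$ and every $x\notin A_1$.

\smallskip
\emph{Step 2: a function of bounded energy.} Define $\sigma_0(x)\in Z_x$ arbitrarily at the
finitely many vertices where it is undefined. Let $u_0$ be the characteristic function of
$\sigma_0(G)\subset V$. Let $\cU$ be the set of functions $u:V\longrightarrow[0,1]$ such
that $u-u_0$ has finite support and
$$\sum_{z\in Z_x}u(z)\,=\,1\qquad\text{for every }x\in G.$$
The set $\cU$ is convex. It is invariant under $\F$, because $\sigma_0$ is a section off a
finite set. Consequently $\xi u$ has finite support whenever $u\in\cU$ and $\xi$ has
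augmentation zero. Define the energy
$$\cE(u)\,=\,\langle\Delta u,u\rangle\,=\,\sum_{s\in S}\|u-su\|^2 .$$
For $u\in\cU$ we have $|\eta u|\leq\|\eta\|_1$ everywhere, where $\|\eta\|_1$ is the sum
of the absolute values of the coefficients of $\eta$. Since $u$ has mass one on each fiber,
$|\langle\eta u,u\rangle|\leq|A_1|\,\|\eta\|_1$. Note that this bound does not involve the
degree of $Z$. Now \eqref{sos} gives
\begin{equation}\label{bochner}
\|\Delta u\|^2-\kappa\,\cE(u)\,=\,\sum_i\|\xi_iu\|^2+\langle\eta u,u\rangle
\,\geq\,-|A_1|\,\|\eta\|_1 .
\end{equation}

Let $\tau=1/(4|S|)$. Then $1-\tau\Delta$ is a convex combination of elements of $\F$, so it
preserves $\cU$. Writing $v=\Delta u$, we have
$$\cE(u-\tau v)\,=\,\cE(u)-2\tau\|v\|^2+\tau^2\sum_{s\in S}\|v-sv\|^2
\,\leq\,\cE(u)-\tau\|v\|^2 .$$
Choose $u\in\cU$ with $\cE(u)\leq\inf_{\cU}\cE+\tau$. The last inequality forces
$\|\Delta u\|\leq1$. So by \eqref{bochner},
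$$\cE(u)\,\leq\,C\,:=\,\kappa^{-1}\big(1+|A_1|\,\|\eta\|_1\big).$$

\smallskip
\emph{Step 3: rounding.} Let $m(x)$ be the maximum of $u$ on $Z_x$. The function $1-m$ on
$G$ has finite support, and $|m(x)-m(xs)|\leq\max_{z\in Z_x}|u(z)-u(zs)|$. Non-amenability
gives a constant $\lambda>0$, depending only on $G$ and $S$, for which the first of the
following inequalities holds:
$$\lambda\sum_{x\in G}(1-m(x))^2\,\leq\,\sum_{x\in G,\ s\in S}(m(x)-m(xs))^2
\,\leq\,\cE(u)\,\leq\,C .$$
Thus $m(x)\leq2/3$ for at most $9C/\lambda$ vertices. At every other vertex let $\sigma(x)$
be the unique point of $Z_x$ where $u>2/3$. It equals $\sigma_0(x)$ for all but finitely
many $x$.

Suppose that $\sigma(x)$ and $\sigma(xs)$ are both defined and
$\sigma(x)s\neq\sigma(xs)$. Then $u(\sigma(x))>2/3$ and $u(\sigma(x)s)<1/3$. Hence there
are at most $9C$ such pairs $(x,s)$. Let $D$ consist of $A$, the vertices with $m\leq2/3$,
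and the vertices $x$ occurring in these pairs. Then $\sigma$ is a section off $D$, and
$|D|\leq|A|+9C/\lambda+9C$.
\end{proof}

\subsection{Proof of semistability for Kazhdan groups}

The set $D$ may have points arbitrarily far from $A$. We remove them using the simple
connectivity and one-endedness of $Y$.

\begin{proof}[Proof of Proposition \ref{extend}]
For each $r$, let $\widehat B(r)$ be the filled set obtained from $B(r)$ by adding the
finite components of its complement. Let $T_r$ be a finite connected graph consisting of
all edges that meet $\widehat B(r)$, together with edge paths in $Y_{\widehat B(r)}$
joining any two of their endpoints outside $\widehat B(r)$. Since $Y$ is simply connected,
$T_r$ lies in a finite subcomplex in which all loops of $T_r$ are null-homotopic. Choose
$\beta(r)>r$ such that the vertices of this subcomplex lie in $B(\beta(r))$.

Choose $r_0$ with $A\subset B(r_0)$, and put $r_{j+1}=r_j+2\beta(r_j)$. We show that
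$R=r_N$ works, where $N$ is given by Lemma \ref{count}.

Take $D$ and $\sigma$ from that lemma. We claim that there are
$r\in\{r_0,\ldots,r_N\}$ and elements $g_0=1,g_1,\ldots,g_k$ of $G$ such that
$$D\,\subset\,\bigcup_{i=0}^k g_iB(r)\quad\text{and the balls $g_iB(\beta(r))$ are pairwise disjoint.}$$
Start with $r=r_0$ and the set of centers $D\cup\{1\}$. If two of the larger balls meet,
discard one of their two centers, never discarding $1$, and replace $r$ by $r+2\beta(r)$.
The smaller balls still cover $D$. The process stops after at most $N$ steps, which proves
the claim.

Let $i\geq1$. The ball $g_iB(\beta(r))$ is disjoint from $A$, so $Z$ is trivial over
$g_iT_r$. The translates by $g_i$ of the chosen paths avoid $D$. Therefore the values of
$\sigma$ at the vertices of $g_iT_r$ outside $g_i\widehat B(r)$ all lie in a single sheet
over $g_iT_r$. Redefine $\sigma$ on $g_i\widehat B(r)$ to take its values in this sheet.
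The graphs $g_iT_r$ are disjoint, so we can do this for all $i\geq1$ at once. The result
is a section off $B(r)\subset B(R)$, and only finitely many values have changed.
\end{proof}

\begin{theorem}\label{kazhdan}
A finitely presented group with property {\rm (T)} is semistable at infinity.
\end{theorem}

\begin{proof}
We may assume that the group is infinite, and we verify the hypothesis of Lemma \ref{crit}.
Given a compact set $K\subset Y$, choose a nonempty filled set $A$ with
$Y_A\cap K=\emptyset$. Take $R$ from Proposition \ref{extend}, and put $K'=K\cup B(R)$.

Given $K''$, choose a filled set $L\supset B(R)$ with $Y_L\cap K''=\emptyset$. Let
$x\in G\setminus L$, and let $H$ be the image of $\pi_1(Y_L,x)$ in $\pi_1(Y_A,x)$. Let
$(Z,z)\longrightarrow(Y_A,x)$ be the connected covering corresponding to $H$. The inclusion
of $Y_L$ lifts to $Z$. This gives a section $\sigma_0$ off $L$ with $\sigma_0(x)=z$.

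Proposition \ref{extend} gives a section $\sigma$ off $B(R)$ that agrees with $\sigma_0$ at
some vertex of $Y_L$. As $Y_L$ is connected, they agree at all its vertices, so
$\sigma(x)=z$. Any edge loop at $x$ that avoids $K'$ now lifts, by means of $\sigma$, to a
closed loop at $z$. Its class therefore lies in $H$. Thus it is homotopic in
$Y_A\subset Y\setminus K$ to a loop in $Y_L\subset Y\setminus K''$.
\end{proof}

\section{Plurisubharmonic functions on the universal cover}\label{secM}

We return to a compact K\"ahler manifold $X$ with $G=\pi_1(X)$.

\begin{defn}\label{pot}
A \textbf{potential of rank two} for $X$ is a pair $(\theta,\psi)$ as follows.
\begin{enumerate}
\item $\theta$ is a smooth closed semipositive $(1,1)$--form on $X$ that has rank at least
two outside a closed analytic subset $E\neq X$.
\item $\psi:\til X\longrightarrow[0,\infty)$ is a smooth function with
$\ddb\psi\geq\theta$ and $|d\psi|\leq C(1+\psi)$ for some constant $C$.
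\end{enumerate}
\end{defn}

\begin{prop}\label{morse}
If $X$ has a potential of rank two, then $G$ is semistable at infinity.
\end{prop}

The proof occupies the rest of this section. Note that $n\geq2$. After adding a point to
$E$, we may assume that it is nonempty. By resolution of singularities \cite{bimi}, a finite
sequence of blow-ups along smooth centers lying over $E$ turns $E$ into a divisor with
simple normal crossings. The new manifold is K\"ahler, it has the same fundamental group,
and $(\theta,\psi)$ pulls back to a potential of rank two. So we assume from now on that
$E=E_1\cup\cdots\cup E_m$, where the $E_j$ are smooth connected hypersurfaces with normal
crossings.

\subsection{A barrier along the degeneracy locus}

For a real $(1,1)$--form $\alpha$ at a point $x$, let $\mu(\alpha)$ be the minimum, over all
complex hyperplanes $H\subset T_xX$, of the trace of $\alpha|_H$ with respect to $\omega$.
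Equivalently, $\mu(\alpha)$ is the sum of the $n-1$ smallest eigenvalues of $\alpha$. The
function $\mu$ is continuous, positively homogeneous and superadditive, and it is
nonnegative on semipositive forms. If $\mu(\alpha)>0$, then $\alpha$ has at least two
positive eigenvalues. For semipositive $\alpha$ the converse holds, so $\mu(\theta)>0$ on
$X\setminus E$.

For closed real $(1,1)$--forms put
$(\alpha,\alpha')=\int_X\alpha\wedge\alpha'\wedge\omega^{n-2}$. We use the same notation
for the classes of real divisors. By the Hodge index theorem, this pairing has signature
$(1,h^{1,1}-1)$ on $H^{1,1}(X,\R)$.

\begin{lemma}\label{index}
There are positive numbers $A,a_1,\ldots,a_m$ such that
$\big(A\theta-\sum_ia_iE_i,\,E_j\big)>0$ for every $j$.
\end{lemma}

\begin{proof}
We have $(\theta,\theta)>0$, $(\theta,E_j)\geq0$, and $(E_i,E_j)\geq0$ for $i\neq j$. Let
$J$ be the set of those $j$ for which $(\theta,E_j)=0$. Consider real divisors $D$ that are
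combinations of the $E_j$, $j\in J$. Write $D=D_+-D_-$, where $D_+$ and $D_-$ are effective
and have no common component.

If $D$ is effective and nonzero, then its class is nonzero, since $(D,\omega)>0$, and it is
orthogonal to $\theta$. So $(D,D)<0$ by the Hodge index theorem. For any $D\neq0$ it
follows that $(D,D)\leq(D_+,D_+)+(D_-,D_-)<0$. Thus the matrix
$\big((E_i,E_j)\big)_{i,j\in J}$ is negative definite, and there is a $D$ with
$(D,E_j)=-1$ for all $j\in J$. For this $D$,
$$0\,\leq\,-(D,D_-)\,=\,(D_-,D_-)-(D_+,D_-)\,\leq\,(D_-,D_-),$$
so $D_-=0$. Put $\sum a_iE_i=D+t\sum_{i=1}^mE_i$, with $t>0$ small. The required inequality
then holds for $j\in J$, whatever $A$ is. It holds for $j\notin J$ once $A$ is large.
\end{proof}

\begin{lemma}\label{barrier}
There are constants $A,c>0$ and a smooth function $\varphi:X\setminus E\longrightarrow\R$
such that
\begin{enumerate}
\item[(a)] $\mu(A\theta+\ddb\varphi)\geq c$ on $X\setminus E$, and
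\item[(b)] $\varphi(x)\to-\infty$ and $|d\varphi(x)|/|\varphi(x)|\to\infty$ as $x$
approaches $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $A$ and $a_i$ from Lemma \ref{index}. Let $s_i$ be a section of $\mathcal O(E_i)$
defining $E_i$, choose a Hermitian metric on this bundle, and put
$l_i=\frac1{2\pi}\log|s_i|^2$. Outside $E_i$ we have $\ddb l_i=-\gamma_i$, where $\gamma_i$
is a smooth closed form on $X$ representing the class of $E_i$. Choose
$0<\epsilon<\min_i a_i$ so small that the forms
$$\beta_j\,=\,A\theta-\sum_ia_i\gamma_i+\epsilon\gamma_j$$
satisfy $\int_{E_j}\beta_j\wedge\omega^{n-2}>0$ for all $j$.

Solving the Laplace equation on $E_j$, we find a smooth function $v_j$ on $E_j$ such that
the trace of $\beta_j+\ddb v_j$ on $TE_j$ is a positive constant. Extend $v_j$ smoothly to
$X$. At a point $x\in E_j$ the form $\ddb|s_j|^2$ is semipositive with kernel $T_xE_j$, so
it has positive trace on every hyperplane other than $T_xE_j$. The set of pairs $(x,H)$
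with $x\in E_j$ is compact. Hence there are constants $B,c_0>0$ such that, for all $j$,
the smooth form
$$\alpha_j\,=\,\beta_j+\ddb\big(v_j+B|s_j|^2\big)$$
satisfies $\mu(\alpha_j)\geq c_0$ at all points of $E_j$. On $X\setminus E$ we have
$\alpha_j=A\theta+\ddb\varphi_j$, where
$$\varphi_j\,=\,\sum_ia_il_i-\epsilon l_j+v_j+B|s_j|^2 .$$
We glue these functions by a standard device (compare \cite{dem}). Set
$$\varphi\,=\,\log\sum_je^{\varphi_j},\qquad w_j\,=\,e^{\varphi_j-\varphi}.$$
Then $\sum w_j=1$ and $d\varphi=\sum w_j\,d\varphi_j$. The function $\log\sum e^{t_j}$ is
convex, so $\ddb\varphi\geq\sum w_j\,\ddb\varphi_j$. Therefore
\begin{equation}\label{mix}
\mu(A\theta+\ddb\varphi)\,\geq\,\sum_jw_j\,\mu(\alpha_j).
\end{equation}

Let $x$ tend to a point $x_0\in E_i$. If $x_0\notin E_j$, then
$\varphi_j-\varphi_i=\epsilon(l_i-l_j)+O(1)\to-\infty$, so $w_j\to0$. If $x_0\in E_j$, then
$\mu(\alpha_j)$ tends to a limit that is at least $c_0$. Hence there is an open
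neighborhood $U$ of $E$ such that the right side of \eqref{mix} is at least $c_0/2$ on
$U\setminus E$. On the compact set $X\setminus U$ we have $\mu(\theta)>0$. Increasing $A$
while keeping $\varphi$ fixed, we obtain (a).

For (b), choose coordinates near $x_0$ in which $E=\{z_1\cdots z_k=0\}$. Each $\varphi_j$
is the sum of a smooth function and a linear combination of
$\log|z_1|,\ldots,\log|z_k|$ with positive coefficients. So $\varphi\to-\infty$. Let
$t=\min_{p\leq k}|z_p|$. Then $|\varphi|=O(|\log t|)$. Evaluating
$d\varphi=\sum w_j\,d\varphi_j$ on the radial vector of a coordinate that realizes the
minimum, we get $|d\varphi|\geq c'/t-O(1)$ with $c'>0$. This proves (b).
\end{proof}

\subsection{Morse theory}

Choose a compactly supported smooth function $\chi\geq0$ on $\til X$ whose $G$--translates
sum to $1$. Let $|\gamma|$ denote word length in $G$, and put
$$\nu(x)\,=\,\sum_{\gamma\in G}|\gamma|\,\chi(\gamma^{-1}x).$$
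Then $\nu\geq0$ is smooth and proper, and its first and second derivatives are bounded.

Let $\til E\subset\til X$ be the preimage of $E$, and let $M=\til X\setminus\til E$. For
small $\delta>0$, the function
$$\Psi_0\,=\,A\psi+\varphi+\delta\nu$$
satisfies $\mu(\ddb\Psi_0)\geq c/2$ on $M$, by Lemma \ref{barrier}(a). Morse functions are
dense in the strong $C^2$ topology. So there is a Morse function $\Psi$ on $M$ with
$$|\Psi-\Psi_0|\leq1,\qquad|d\Psi-d\Psi_0|\leq1,\qquad\mu(\ddb\Psi)>0 .$$
Put $M_a=\{x\in M\,\mid\,\Psi(x)\geq a\}$. Since $\Psi$ tends to $-\infty$ at each point of
$\til E$, the set $M_a$ is closed in $\til X$. Any given compact subset of $\til X$ is
disjoint from $M_a$ when $a$ is large.

\begin{lemma}\label{push}
Let $a<b$ be regular values of $\Psi$. Every loop in $M_a$ based at a point of $M_b$ is
homotopic in $M_a$, relative to the base point, to a loop in $M_b$.
\end{lemma}

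\begin{proof}
The set $W=\Psi^{-1}([a,b])$ need not be compact, but it is closed in $\til X$ and hence
complete. Suppose that a sequence $x_k\in W$ leaves every compact set. Then
$\nu(x_k)\to\infty$. From $A\psi+\varphi+\delta\nu\leq b+1$ on $W$, we deduce that
$\varphi(x_k)\to-\infty$ and $\psi(x_k)=O(|\varphi(x_k)|)$. In particular the images of
the $x_k$ in $X$ approach $E$. Definition \ref{pot} gives
$|d\psi(x_k)|=O(|\varphi(x_k)|)$, and so $|d\Psi(x_k)|\to\infty$ by
Lemma \ref{barrier}(b).

Thus $|d\Psi|\geq1$ outside a compact subset of $W$. So $W$ contains only finitely many
critical points, and $\Psi$ satisfies the Palais--Smale condition on $W$. Morse theory
\cite{palais}, applied to $-\Psi$, shows that $M_a$ is obtained from $M_b$, up to homotopy
relative to $M_b$, by attaching one cell for each critical point in $W$. The dimension of
the cell is the number of positive eigenvalues of the real Hessian $Q$ of $\Psi$ at that
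point.

Since $\mu(\ddb\Psi)>0$, there is a complex two-dimensional subspace $P$ of the tangent
space on which $\ddb\Psi$ is positive. This means that $Q(v)+Q(iv)>0$ for all nonzero
$v\in P$. If $Q\leq0$ on a real subspace $P'\subset P$, then $P'\cap iP'=0$, and so
$\dim_\R P'\leq2$. Hence $Q$ has at least two positive eigenvalues. All the cells therefore
have dimension at least two, and the lemma follows by cellular approximation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{morse}]
Each $E_j$ has real codimension two. By general position, $X$ has a smooth triangulation
whose one-skeleton is disjoint from $E$. Lift it to $\til X$, and let $T$ be the
one-skeleton of the lift. The function $\varphi$ is bounded on $T$ and $\psi\geq0$, so
$\Psi\geq\delta\nu-O(1)$ on $T$. Therefore $T\setminus M_a$ is relatively compact for
every $a$.

We apply Lemma \ref{crit} with $Y=\til X$. Given $K$, choose a regular value $a$ with
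$M_a\cap K=\emptyset$. Let $K'$ be a compact set containing $K$ and $T\setminus M_a$. Given
$K''$, choose a regular value $b>a$ with $M_b\cap K''=\emptyset$. All but finitely many
vertices lie in $M_b$. An edge loop in $\til X\setminus K'$ based at such a vertex lies in
$M_a$. By Lemma \ref{push}, it is homotopic in $M_a\subset\til X\setminus K$ to a loop in
$M_b\subset\til X\setminus K''$.
\end{proof}

\section{Semistability for K\"ahler groups}\label{secK}

\subsection{Holomorphic maps to Hilbert space}

\begin{lemma}\label{ranktwo}
Let $F:\til X\longrightarrow\cH$ be a holomorphic map to a Hilbert space, equivariant for
an action of $G$ by complex affine isometries. If $dF$ has rank at least two at some point,
then $X$ has a potential of rank two.
\end{lemma}

\begin{proof}
Put $\psi=\|F\|^2$ and $\theta=\ddb\psi$. The form $\theta$ is closed. Up to a constant it
is the pullback of the flat K\"ahler form of $\cH$, so it is semipositive and
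$G$--invariant, and it has the same rank as $dF$. The set where this rank is at most one
is $G$--invariant. It is analytic, being the common zero set of the holomorphic forms
$d(\ell F)\wedge d(\ell'F)$, with $\ell,\ell'\in\cH^*$. Finally $|dF|$ is invariant, hence
bounded, and $|d\psi|\leq2\|F\|\,|dF|\leq C(1+\psi)$.
\end{proof}

\begin{lemma}\label{betti}
If some finite cover of $X$ has positive first Betti number, then $G$ is semistable at
infinity.
\end{lemma}

\begin{proof}
By Theorem \ref{known}(1), we may assume that $b_1(X)>0$. If the Albanese image of $X$ has
dimension at least two, then we apply Lemma \ref{ranktwo} and Proposition \ref{morse} to
the lift of the Albanese map to the universal covers.

Otherwise, Stein factorization of the Albanese map gives a holomorphic map with connected
fibers from $X$ onto a compact Riemann surface $\Sigma$ of positive genus. Give $\Sigma$
the orbifold structure defined by the multiple fibers. There is an exact sequence
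$$1\,\longrightarrow\,N\,\longrightarrow\,G\,\longrightarrow\,\pi_1^{\rm orb}(\Sigma)
\,\longrightarrow\,1,$$
where $N$ is the image of the fundamental group of a smooth fiber
\cite[Section 4.1]{delzant}. So $N$ is finitely generated and has infinite index. If $N$
is infinite, then Theorem \ref{known}(2) applies. If $N$ is finite, then $G$ is
quasi-isometric to the fundamental group of a closed surface whose universal cover is the
plane, and Theorem \ref{known}(1) applies.
\end{proof}

It remains to treat maps of rank one. Let $\D$ denote the unit disk.

\begin{lemma}\label{rankone}
Let $F$ be a nonconstant equivariant holomorphic map as in Lemma \ref{ranktwo}, and suppose
that $dF$ has rank at most one everywhere. Then, for $\Omega=\C$ or $\Omega=\D$, there are
a homomorphism $\rho:G\longrightarrow{\rm Aut}(\Omega)$ and a nonconstant
$\rho$--equivariant holomorphic map $g:\til X\longrightarrow\Omega$.
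\end{lemma}

\begin{proof}
We first show that near each point $x$ there is a factorization
\begin{equation}\label{factor}
F\,=\,\Phi\circ h,
\end{equation}
where $h$ is a holomorphic function with values in a disk and $\Phi$ is an injective
holomorphic map from this disk to $\cH$. After a translation, assume that $F(x)=0$. Choose
$\ell\in\cH^*$ with $\ell F$ nonconstant, and write the germ of $\ell F$ at $x$ as $h_0^k$
with $k$ maximal. As $h_0$ is not a proper power, its Milnor fiber is connected
\cite{MM}, \cite[Chapter 3]{dimca}. So $h_0$ maps a small neighborhood of $x$ onto a disk,
and over the punctured disk it is a submersion with connected fibers. The map $F$ is
constant on these fibers, because $\ker dF=\ker dh_0$ along them. By the removable
singularity theorem, $F=\Phi_0\circ h_0$ with $\Phi_0$ holomorphic, and
$\ell\Phi_0(t)=t^k$.

Let $d$ be the greatest common divisor of the exponents occurring in the Taylor series of
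$\Phi_0$. Write $\Phi_0(t)=\Phi(t^d)$ and $h=h_0^d$. If $\Phi(t)=\Phi(t')$, then
$t'=\zeta t$ for some $\zeta$ with $\zeta^{k/d}=1$. For $\zeta\neq1$ the map
$\Phi(t)-\Phi(\zeta t)$ is not identically zero, so its zero at $0$ is isolated. Hence
$\Phi$ is injective on a smaller disk, and \eqref{factor} is proved.

Next we glue the disks. Call a \textbf{branch} a germ of an injective holomorphic map
$(\C,t)\longrightarrow\cH$, taken up to biholomorphic change of parameter. We use the
following fact.

\smallskip
$(*)$ \emph{Let $\Phi_1,\Phi_2$ be injective and holomorphic near $0$. If
$\Phi_1(t_j)=\Phi_2(t_j')$ for sequences $t_j,t_j'\to0$ with $t_j\neq0$, then $\Phi_1$ and
$\Phi_2$ define the same branch at $0$.}
\smallskip

To see this, assume that $\Phi_1(0)=\Phi_2(0)=0$. Choose a linear form $\ell'$ and
parameters such that $\ell'\Phi_1(t)=t^p$ and $\ell'\Phi_2(t)=t^q$, with $p,q\geq1$. Write
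$t_j=\tau_j^q$. Along a subsequence, $t_j'=\zeta\tau_j^p$ for a fixed root of unity
$\zeta$. Then $\Phi_1(\tau^q)=\Phi_2(\zeta\tau^p)$ identically. Near $0$ the left side is
$q$--to--one and the right side is $p$--to--one. So $p=q$ and
$\Phi_1(t)=\Phi_2(\zeta t)$, which proves $(*)$.

Injective holomorphic maps of disks into $\cH$ provide charts on the set $\mathcal B$ of
all branches. These make $\mathcal B$ a one-dimensional complex manifold, which is
Hausdorff by $(*)$. The group $G$ acts holomorphically on $\mathcal B$. Send $x\in\til X$
to the branch of $\Phi$ at $h(x)$, where $\Phi$ and $h$ are as in \eqref{factor}. By $(*)$
this is independent of the factorization, so we obtain a nonconstant equivariant
holomorphic map $\til X\longrightarrow\mathcal B$.

The component $\Sigma$ of $\mathcal B$ containing the image is a $G$--invariant Riemann
surface. It is noncompact, since evaluation gives a nonconstant holomorphic map
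$\Sigma\longrightarrow\cH$. So its universal cover $\Omega$ is $\C$ or $\D$. Let
$g:\til X\longrightarrow\Omega$ be a lift. For $\gamma\in G$, the action of $\gamma$ on
$\Sigma$ has a unique lift $\rho(\gamma)$ to $\Omega$ with
$g\circ\gamma=\rho(\gamma)\circ g$. By uniqueness, $\rho$ is a homomorphism.
\end{proof}

\subsection{Equivariant maps to the disk}

\begin{prop}\label{disk}
Suppose that every finite cover of $X$ has first Betti number zero, and that there are
$\rho$ and $g$ as in the conclusion of Lemma \ref{rankone}. Then $X$ has a potential of
rank two.
\end{prop}

\begin{proof}
The group $\Gamma=\rho(G)$ is infinite, for otherwise $g$ would descend to a nonconstant
holomorphic function on a compact manifold. An infinite finitely generated virtually
solvable group has a subgroup of finite index that surjects onto $\Z$. So $\Gamma$ is not
virtually solvable. Hence $\Omega=\D$, and $\Gamma$ is Zariski dense in
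${\rm PSL}_2(\C)$.

\smallskip
\emph{Step 1: integrality.} The group $G$ does not surject onto $\Z$. It is not a
nontrivial amalgam either. Indeed, if both indices were two, then $G$ would surject onto
the infinite dihedral group, and the other cases are excluded by Theorem \ref{gs}. So $G$
has Serre's property (FA) \cite[I.6.1]{serre}. This property passes to $\Gamma$ and to its
preimage $\widehat\Gamma\subset{\rm SL}_2(\C)$ \cite[I.6.3]{serre}. Consequently all
elements of $\widehat\Gamma$ have algebraic integers as eigenvalues \cite[I.6.2]{serre}.
Their traces lie in a finitely generated field, so they generate a number field $k$.

Extend each embedding $\sigma:k\longrightarrow\C$ to an automorphism of $\C$, and apply it
to $\rho$. This gives Zariski dense representations $\rho^\sigma$ with the same kernel as
$\rho$. Through them, $\Gamma$ acts properly discontinuously on $\prod_\sigma\Hy^3$. To see
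this, choose $q_1,\ldots,q_4\in\widehat\Gamma$ forming a basis of the space of
$2\times2$ matrices. Suppose that $q\in\widehat\Gamma$ moves a base point by a bounded
distance. Then the numbers ${\rm tr}(qq_j)$ are integers of $k$ all of whose conjugates are
bounded. They take only finitely many values, and they determine $q$.

\smallskip
\emph{Step 2: the potential.} Let $f_\sigma:\til X\longrightarrow\Hy^3$ be the
$\rho^\sigma$--equivariant map given by Theorem \ref{harm}. Give $\D$ the Poincar\'e
metric, and consider the equivariant pluriharmonic map
$$f\,=\,(g,(f_\sigma)_\sigma)\,:\,\til X\,\longrightarrow\,N\,=\,\D\times\prod_\sigma\Hy^3 .$$
Define a semipositive $(1,1)$--form by $\theta(v,iv)=|df(v)|^2+|df(iv)|^2$. It is
$G$--invariant. It is a constant multiple of
$i\langle\partial f\wedge\overline\partial f\rangle$, and pluriharmonicity says that
$\partial f$ and $\overline\partial f$ are closed for the covariant exterior derivative.
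So $\theta$ is closed.

Fix $o\in N$ and put $\psi=d(o,f)^2$. The manifold $N$ is complete, simply connected and
nonpositively curved. So $d(o,\cdot)^2$ is smooth, and its Hessian is at least twice the
metric. Since $f$ is harmonic on every complex curve, it follows that
$\ddb\psi\geq\theta$. Also $|d\psi|\leq2\sqrt\psi\,|df|\leq C(1+\psi)$.

The common zero set of the holomorphic forms $dg\wedge\partial f_\sigma$ is a
$G$--invariant analytic subset of $\til X$. Outside it, $\theta$ has rank at least two. So
$(\theta,\psi)$ is a potential of rank two unless all these forms vanish identically.

\smallskip
\emph{Step 3: the forms do not all vanish.} Suppose that they do. Near a smooth point of a
reduced fiber of $g$, there are coordinates in which $g=z_1^p+{\rm const}$. In these
coordinates each $f_\sigma$ depends only on $z_1$. Hence $f$ is constant on every connected
component of every fiber of $g$.

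The maps $f$ and $g$ descend to $\widehat X=\til X/\ker\rho$. There $f$ is proper, because
$\Gamma$ acts cocompactly on $\widehat X$ and properly discontinuously on $N$. Thus all
connected components of the fibers of $g:\widehat X\longrightarrow\D$ are compact. By the
Stein factorization theorem for such maps \cite{cartan}, the space of these components is
a Riemann surface $\Sigma$, and the quotient map $\widehat X\longrightarrow\Sigma$ is
proper and holomorphic. So $\Gamma$ acts holomorphically, properly discontinuously and
cocompactly on $\Sigma$.

By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index. The
compact Riemann surface $\Sigma/\Gamma_0$ has an infinite connected covering, so its genus
is positive. The finite cover $\widehat X/\Gamma_0$ of $X$ maps holomorphically onto it,
and therefore carries a nonzero holomorphic one-form. This contradicts the hypothesis on
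Betti numbers.
\end{proof}

\subsection{Proof of semistability for K\"ahler groups}

\begin{theorem}\label{main}
Let $X$ be a compact connected K\"ahler manifold. Then $G=\pi_1(X)$ is semistable at
infinity.
\end{theorem}

\begin{proof}
If $G$ has property (T), this is Theorem \ref{kazhdan}. If some finite cover of $X$ has
positive first Betti number, it is Lemma \ref{betti}. In the remaining case, take the map
$F$ given by Theorem \ref{mok}. If $dF$ has rank at least two somewhere, then $X$ has a
potential of rank two by Lemma \ref{ranktwo}. If not, it has one by Lemma \ref{rankone} and
Proposition \ref{disk}. Proposition \ref{morse} completes the proof.
\end{proof}

Theorems \ref{kazhdan}, \ref{main} and \ref{known}(3) give the homological statement.

\begin{cor}\label{h2}
Let $G$ be a K\"ahler group, or a finitely presented group with property {\rm (T)}. Then
$H^2(G,\,\ZG)$ is free abelian.
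\end{cor}

In \cite{BM}, the freeness of $H^2(G,\,\ZG)$ is deduced from that of $\pi_2$. The exact
sequence used there can now be applied in the opposite direction.

\begin{cor}\label{pi2}
Let $M$ be a closed connected smooth $4$--manifold whose fundamental group $G$ is K\"ahler
or has property {\rm (T)}. Then $\pi_2(M)$ is free abelian. In particular, this holds for
every compact K\"ahler surface.
\end{cor}

\begin{proof}
Poincar\'e duality and the Hurewicz theorem give
$$H^2(M,\,\ZG)\,\cong\,H^2_c(\til M,\,\Z)\,\cong\,H_2(\til M,\,\Z)\,\cong\,\pi_2(M).$$
So the spectral sequence of the universal covering yields an exact sequence
$$0\,\longrightarrow\,H^2(G,\,\ZG)\,\longrightarrow\,\pi_2(M)\,\longrightarrow\,
{\rm Hom}_G(\pi_2(M),\,\ZG).$$
The last group embeds in a countable product of copies of $\Z$, and every countable
subgroup of such a product is free \cite[Theorem 19.2]{fuchs}. As $\pi_2(M)$ is countable,
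it is an extension of a free abelian group by $H^2(G,\,\ZG)$. This extension splits, and
Corollary \ref{h2} applies.
\end{proof}

\subsection{Duality groups}

By Bieri and Eckmann \cite{be}, a group $G$ of type $FP$ is a duality group of dimension
$d$ if $H^i(G,\,\ZG)$ vanishes for $i\neq d$ and is torsion-free for $i=d$. The dualizing
module is then $H^d(G,\,\ZG)$.

\begin{prop}\label{dual}
Let $G$ be a K\"ahler group of cohomological dimension two. Then $G$ is a duality group,
and its dualizing module is free as an abelian group.
\end{prop}

\begin{proof}
A finitely presented group of cohomological dimension two is infinite and of type $FP$. An
infinite K\"ahler group has one end \cite{gromov, abr}, so
$H^0(G,\,\ZG)=H^1(G,\,\ZG)=0$. The only remaining group is $H^2(G,\,\ZG)$, which is free
abelian by Corollary \ref{h2}.
\end{proof}

\end{document}
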